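\documentclass[runningheads]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\spnewtheorem{observation}{Observation}{\bfseries}{\itshape}
\newcommand{\BPPT}{\textsc{BPPT}}
\newcommand{\MWIS}{\textsc{MWIS}}
\newcommand{\UC}{\mathit{UC}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\THB}{TH}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title{Tight Bounds for Path-constrained Packing on Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
In \emph{Budgeted Path-constrained Packing on Trees (\BPPT)} we are given an edge-weighted tree and a family of paths with positive integer budgets. We seek a heaviest edge set that respects the budget of every path. The \emph{congestion} $C$ is the largest number of paths through an edge, and the \emph{unit congestion} $\UC$ counts only paths of budget one. Fiorini, Luqu\'e, Pabst and Peis gave a $(2+\UC/2)$-approximation, showed that the standard LP relaxation allows nothing better, and left open whether a sublinear factor is possible. We give a randomized polynomial-time $O(\UC/\log^2\UC)$-approximation for arbitrary trees, budgets and weights. This is optimal up to a constant factor unless $\mathsf{NP}\subseteq\mathsf{BPP}$. We also give a deterministic $(C+1)/2$-approximation relative to the standard LP relaxation, which determines its integrality gap for every value of $C$.
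\end{abstract}

\section{Introduction}

A packing integer program has the form $\max\{w^\intercal x : Ax\le b,\ x\in\{0,1\}^n\}$ with nonnegative integer data. If $A$ is totally unimodular, it is solved by its \emph{standard LP relaxation}
\begin{equation}\label{eq:LP}
\OPT_{\mathrm{LP}} := \max\{w^\intercal x : Ax\le b,\ x\in[0,1]^n\}.
\end{equation}
Much less is known when $A$ is only the support of a totally unimodular matrix. Fiorini, Luqu\'e, Pabst and Peis~\cite{FLPP} recently took up one of the basic cases, the supports of transposed network matrices. The rows of such a matrix are incidence vectors of paths in a tree, which gives the following problem.

\medskip
\noindent\textsc{Budgeted Path-constrained Packing on Trees (\BPPT)}
\begin{description}
\item[Input:] A tree $T$ with a set $E$ of $n$ edges, weights $w\in\mathbb{Z}_{\ge0}^E$, and $m\ge1$ \emph{commodities}, each a path $P_i\subseteq E$ with a \emph{budget} $b_i\in\mathbb{Z}_{\ge1}$.
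\item[Goal:] Maximize $w(F):=\sum_{e\in F}w_e$ over the sets $F\subseteq E$ that contain at most $b_i$ edges of each $P_i$.
\end{description}

A \emph{unit commodity} is one of budget $1$. The \emph{congestion} $C$ is the maximum number of commodities through an edge, and the \emph{unit congestion} $\UC\le C$ is the maximum number of unit commodities through an edge. If $T$ is a star and all budgets are $1$, we obtain the Maximum Weight Independent Set problem (\MWIS) in graphs of maximum degree $\Delta=C=\UC$. On general trees, neither parameter bounds the number of edges that conflict with a given edge, and larger budgets do not correspond to pairwise conflicts at all.

\subsection{Related Work}

\noindent\textbf{Path-constrained packing.}
The main theorem of~\cite{FLPP} is a $(2+\UC/2)$-approximation, which matches the integrality gap of~\eqref{eq:LP} for each value of $\UC$. In terms of $C$, that paper gives a $(1+C/2)$-approximation and places the gap in the interval $[(C+1)/2,\,(C+2)/2]$. It also achieves the factor $\lceil (C+1)/3\rceil$ in time $n^{O(C^2)}$. The factor $C-1+1/C$ follows from work on hypergraph $b$-matching~\cite{PP}. All of these bounds are linear, and~\cite{FLPP} asks whether the sublinear guarantees known for \MWIS{} extend to \BPPT.

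\medskip
\noindent\textbf{Maximum weight independent set.}
Building on the vector colorings of Karger, Motwani and Sudan~\cite{KMS}, Halld\'orsson~\cite{Hall} and Halperin~\cite{Halp} obtained the factor $O(\Delta\log\log\Delta/\log\Delta)$. For maximum independent set, Bansal, Gupta and Guruganesh~\cite{BGG} bounded the gap of the Lov\'asz theta function by $\tilde O(\Delta/\log^{3/2}\Delta)$ and gave an $\tilde O(\Delta/\log^2\Delta)$-approximation with running time exponential in $\Delta$. Here $\tilde O$ hides powers of $\log\log\Delta$. Austrin, Khot and Safra~\cite{AKS} proved $\Omega(\Delta/\log^2\Delta)$-hardness under the unique games conjecture, and Bhangale and Khot~\cite{BK} removed the need for the conjecture.

\medskip
\noindent\textbf{Independent sets and entropy.}
Entropy arguments for independent sets in sparse graphs go back to Shearer~\cite{She}. Potentials that trade entropy against the number of edges~\cite{Dav} recently led to a proof of the Ajtai--Erd\H{o}s--Koml\'os--Szemer\'edi conjecture~\cite{OAI}. A weighted version~\cite{DDMNS} gives an $\Omega(\log\Delta/(r\Delta))$ fraction of the weight in $K_r$-free graphs. This does not help in the range that is critical for us, where $r$ is about $\log\Delta$. We use an entropy potential together with two other ideas. One is the principle of Liu \emph{et al.}~\cite{LMRRW} that local arguments about a Gibbs measure remain valid for Glauber dynamics long before it mixes. The other is a second moment computation in the style of the Bochner-type identity of Boudou \emph{et al.}~\cite{BCDP}.

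\medskip
\noindent\textbf{Fractional local ratio.}
Like the main algorithm of~\cite{FLPP}, our LP-based algorithm uses the fractional local ratio technique of Bar-Yehuda \emph{et al.}~\cite{BHNSS}. We follow~\cite{FLPP} in cutting commodities into unit-budget pieces and searching for an edge whose neighborhood has small LP mass.

\subsection{Our Results}

Our main result is a randomized $O(\UC/\log^2\UC)$-approximation for \BPPT{} (Theorem~\ref{thm:main}). Its running time is polynomial even when $\UC$ is part of the input, and it makes no assumption on the commodities of larger budget. This answers the question of~\cite{FLPP}. Together with~\cite{BK}, it determines the approximability of \BPPT{} up to a constant factor, in terms of both $\UC$ and $C$ (Corollary~\ref{cor:tight}). The hidden constant is large, so the LP-based guarantees remain better for small $\UC$.

The algorithm rounds a semidefinite relaxation. A tensor product construction first replaces all larger budgets by the requirement that the solution be an antichain. We then use the tree to extract sparse conflict graphs, one for each order of magnitude of the fractional values. There are $\Theta(\log\log\UC)$ such graphs, and treating each with a black-box \MWIS{} algorithm would lose this factor. We avoid the loss with a bound that improves geometrically as the fractional values move away from $1/\log\UC$ in either direction (Proposition~\ref{prop:graph}).

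Our second result is a deterministic $(C+1)/2$-approximation relative to~\eqref{eq:LP} (Theorem~\ref{thm:C}). It shows that the integrality gap is exactly $(C+1)/2$, closing the interval left in~\cite{FLPP}, and it improves on the polynomial-time guarantees in terms of $C$ listed above for every $C\ge3$. The new step is to cut commodities in the interior of edges.

\section{An $O(\UC/\log^2\UC)$-approximation Algorithm}\label{sec:main}

The \emph{theta body} $\THB(H)$ of a graph $H$ is the set of all $x\in\mathbb{R}^{V(H)}$ for which there are vectors $\bu_0$ and $\bu_e$, $e\in V(H)$, with
\[
\|\bu_0\|=1,\qquad \langle\bu_0,\bu_e\rangle=\|\bu_e\|^2=x_e,\qquad \langle\bu_e,\bu_f\rangle=0\ \text{ for adjacent } e,f.
\]
Let $G$ be the graph with vertex set $E$ in which two edges are adjacent if some unit commodity contains both. Writing $x(P):=\sum_{e\in P}x_e$, we consider the relaxation
\begin{equation}\label{eq:SDP}
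\OPT_{\mathrm{SDP}} := \max\{w^\intercal x : x\in\THB(G),\ x(P_i)\le b_i\text{ for all } i\}.
\end{equation}
In this section we prove the following.

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that, given a \BPPT{} instance with $\UC\ge2$, returns a feasible solution of expected weight
\[
\Omega\!\left(\frac{\log^2\UC}{\UC}\right)\cdot\OPT_{\mathrm{SDP}}.
\]
\end{theorem}

\begin{corollary}\label{cor:tight}
Unless $\mathsf{NP}\subseteq\mathsf{BPP}$, the best approximation factor achievable in randomized polynomial time on instances with $\UC\le k$ is $\Theta(k/\log^2k)$ as $k\to\infty$. The same holds for instances with $C\le k$.
\end{corollary}

We need one subroutine that does not involve the tree. A \emph{vector $(q+1)$-coloring} of a graph assigns unit vectors to its vertices so that adjacent vertices have inner product at most $-1/q$. For $s>0$ let
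\[
\varphi(s):=-\ln(1-\mathrm{e}^{-s})=\ln\Big(1+\frac1{\mathrm{e}^s-1}\Big).
\]
This function is decreasing and convex, satisfies $\varphi(\varphi(s))=s$, and obeys
\begin{equation}\label{eq:phi}
\mathrm{e}^{-s}\le\varphi(s)\le\ln(1+1/s)\le s^{-1/2},\qquad \varphi(s)\le 2s^{-2}.
\end{equation}
Define
\[
\gamma(d,q):=\frac{\ln d}{20\,d\,\varphi\big(\frac{\ln d}{4q}\big)}
\qquad\text{and}\qquad
\mu(H):=\sum_{uv\in E(H)}\max\{w_u,w_v\}
\]
for a graph $H$ with vertex weights $w$.

\begin{proposition}\label{prop:graph}
There is an absolute constant $d_0$ with the following property. Let $d\ge d_0$ and $1\le q\le d$. Let $H$ be a graph with vertex weights in $\{1,2,4,\dots\}$ that has a vector $(q+1)$-coloring. Given $H$, $w$, $d$ and $q$, a randomized algorithm finds an independent set of expected weight at least
\[
\gamma(d,q)\,\big(w(V(H))-2\mu(H)/d\big)
\]
in time polynomial in $d$ and $w(V(H))$.
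\end{proposition}

We prove Proposition~\ref{prop:graph} in Appendix~\ref{app:graph}. Section~\ref{sec:descr} describes the algorithm for Theorem~\ref{thm:main}, and Section~\ref{sec:analysis} analyzes it.

\subsection{Description of the Algorithm}\label{sec:descr}

Root $T$ arbitrarily. An edge $f$ is \emph{above} an edge $e\ne f$, and $e$ is \emph{below} $f$, if $f$ lies on the path from the root to $e$. Two distinct edges are \emph{comparable} if one is above the other, and \emph{incomparable} otherwise. Chains and antichains refer to this order. The highest vertex of a path is its \emph{apex}. It splits the path into two chains, called its \emph{sides}, and the path is \emph{bent} if both are nonempty. Let $G^+$ be obtained from $G$ by joining all comparable pairs.

To \emph{thin} a set $Y$ with probabilities $p_e$ and a set $D$ of pairs, we sample each $e\in Y$ independently with probability $p_e$. For each pair in $D$ whose members were both sampled, we then delete a member of smallest weight. The expected weight that remains is at least
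\begin{equation}\label{eq:thin}
\sum_{e\in Y}p_ew_e-\sum_{\{e,f\}\in D}p_ep_f\min\{w_e,w_f\}.
\end{equation}

\noindent\textbf{Step 0: Preprocessing.}
Let $\Lambda$ be the smallest power of two with $k:=\Lambda^3\ge\max\{\UC,k_0\}$, and let $L:=\ln k$. The absolute constant $k_0$ is large enough to ensure $\sqrt\Lambda\ge\max\{d_0,2L^2,2\}$.

We may assume $w\ne0$. Set all weights below $\max_e w_e/(2n)$ to zero, and round the others down to powers of two. Since every single edge is a feasible solution, this decreases $\OPT_{\mathrm{SDP}}$ by a factor of at most $4$. After scaling, the positive weights are powers of two in $[1,4n]$.

The feasible region of~\eqref{eq:SDP} contains $0$ and all standard unit vectors. Hence the ellipsoid method~\cite{GLS} finds a rational feasible $x$ with $w^\intercal x\ge\OPT_{\mathrm{SDP}}/2$ in polynomial time. The vectors $\bu_e$ are needed only in the analysis.

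\medskip
\noindent\textbf{Step 1: Blocks.}
We partition $E$ in two ways. Let $h(e)$ be the sum of $x_f$ over all edges $f$ above $e$. The \emph{band} of $e$ is the integer $\lfloor 2h(e)\rfloor$. Next, starting from $R_1:=E$, define
\[
E_i:=\{e\in R_i : e\text{ is adjacent in $G$ to every edge of $R_i$ above }e\},\quad R_{i+1}:=R_i\setminus E_i.
\]
The topmost edges of $R_i$ belong to $E_i$, so the sets $E_1,\dots,E_n$ partition $E$. The \emph{layer} $\lambda(e)$ is the index $i$ with $e\in E_i$.

Divide the edges of positive weight into ten parts according to their band modulo $5$ and their layer modulo $2$, and keep a part that maximizes $\sum w_ex_e$. A \emph{block} is the set of kept edges in one band. For an edge $e$ of a block $B$, let $K_{e,i}$ be the set of edges of $B\cap E_i$ above $e$, and put
\[
x'_e:=x_e\prod_{i\ne\lambda(e)}\big(1-x(K_{e,i})\big).
\]
Steps 2 to 4 compute an independent set $F_B$ of $G^+[B]$ for each block $B$. The algorithm returns the union of the sets $F_B$.

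\medskip
\noindent\textbf{Step 2: Grading.}
For $e\in B$, let $\psi(e)$ be an edge farthest from the root among the edges $f\in B$ that are equal to or below $e$ and satisfy $w_f\ge w_e$. Put $Y:=\psi(B)$ and $y_f:=x'(\psi^{-1}(f))$ for $f\in Y$.

\medskip
\noindent\textbf{Step 3: Classes.}
Split $Y$ into the classes
\[
Y_\infty:=\{e\in Y: y_e\le L^{-2}\},\qquad Y_q:=\{e\in Y\setminus Y_\infty : 1/q<y_e\le2/q\},
\]
where $q$ runs over the powers of two with $2\le q<2L^2$. Each class yields a candidate, and $F_B$ is the heaviest candidate. The candidate for $Y_\infty$ is obtained by thinning it with probabilities $p_e:=y_eL^2/(8k)$ and all pairs adjacent in $G^+$.

\medskip
\noindent\textbf{Step 4: The candidate for $Y_q$.}
The \emph{window} of an edge $e$ is $\lfloor\log_\Lambda w_e\rfloor$.
\begin{enumerate}
\item[(a)] Split $Y_q$ according to the parity of the window, and let $Y'$ be the heavier part. Call $e\in Y'$ \emph{crowded} if at least $\Lambda^2$ edges of $Y'$ lie below $e$ and have the same window as $e$. Let $Y''$ be the set of edges of $Y'$ that are not crowded.
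\item[(b)] The \emph{head} of $e\in Y''$ is the highest edge of $Y''$ that has the same window as $e$ and is equal to or above $e$. Edges with the same head form a \emph{cluster}. Edges with the same head and the same weight form a \emph{group}. A group has \emph{type} $j$ if its size lies in $[2^j,2^{j+1})$.
\item[(c)] For each type $j$ that occurs, form a set $Z_j$ as follows: from each cluster that has groups of type $j$, take the one whose edges have the largest weight. Fix $j$ maximizing $2^{j/4}w(Z_j)$.
\item[(d)] An adjacent pair of $G^+[Z_j]$ is \emph{essential} if its members have the same window and lie in different clusters. All other adjacent pairs are \emph{minor}. Thin $Z_j$ with the uniform probability $p:=1/(12\Lambda^2)$ and the minor pairs, and call the result $Z$. Apply Proposition~\ref{prop:graph} to $G^+[Z]$ with parameters $q$ and $d:=2^{-j/4}\Lambda$.
\end{enumerate}

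\subsection{Analysis}\label{sec:analysis}

We begin with two standard facts about the theta body and one about trees.

\begin{observation}\label{obs:theta}
Let $x\in\THB(H)$ be represented by vectors $\bu_0$ and $\bu_e$.
\begin{enumerate}
\item[(a)] For a clique $K$ let $\bu_K:=\sum_{e\in K}\bu_e$ and $\bar\bu_K:=\bu_0-\bu_K$. Then
\[
\langle\bu_0,\bu_K\rangle=\|\bu_K\|^2=x(K),\qquad \langle\bu_0,\bar\bu_K\rangle=\|\bar\bu_K\|^2=1-x(K),
\]
and $\bar\bu_K\perp\bu_e$ for all $e\in K$. In particular, $x(K)\le1$.
\item[(b)] The vertices with $x_e\ge1/q$ induce a graph with a vector $(q+1)$-coloring.
\end{enumerate}
\end{observation}

\begin{proof}
Part (a) follows by expanding the inner products. For (b), vertices with $x_e=1$ are isolated in the induced graph by (a). To each other vertex assign the unit vector $(\bu_e-x_e\bu_0)/\sqrt{x_e(1-x_e)}$. For adjacent $e,f$ the inner product is $-\sqrt{x_ex_f/((1-x_e)(1-x_f))}\le-1/q$. \qed
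\end{proof}

\begin{observation}\label{obs:tree}
Let $e',f'$ be incomparable, let $e$ be equal to or below $e'$, and let $f$ be equal to or below $f'$. Then $e,f$ are incomparable, and every path that contains $e$ and $f$ also contains $e'$ and $f'$.
\end{observation}

\begin{proof}
The subtrees hanging from $e'$ and $f'$ are disjoint, and they can be left only through $e'$ and $f'$, respectively. \qed
\end{proof}

The next lemma shows that Step 1 disposes of all budgets larger than one at a constant cost.

\begin{lemma}\label{lem:blocks}
\begin{enumerate}
\item[(a)] If $F_B$ is independent in $G^+[B]$ for each block $B$, then $F:=\bigcup_BF_B$ is feasible.
\item[(b)] For each block $B$ we have $x'|_B\in\THB(G^+[B])$ and $x'_e\ge x_e/2$ for all $e\in B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The bands of different blocks differ by at least $5$, so edges $e,f$ in different blocks satisfy $|h(e)-h(f)|>2$. On a unit commodity $P$, the values of $h$ differ by at most $x(P)\le1$. Thus $P$ meets at most one block, and $|F\cap P|\le1$.

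Now let $P$ have budget $b\ge2$, and suppose that $|F\cap P|\ge b+1$. Then at least $b-1$ pairs of edges of $F$ are consecutive along a side of $P$. The members of such a pair are comparable, so they lie in different blocks. Hence the subpath from the upper member (included) to the lower member (excluded) has $x$-mass greater than $2$. These subpaths are edge-disjoint, so $x(P)>2(b-1)\ge b$, a contradiction.

(b) By definition, comparable edges in the same layer are adjacent in $G$. We claim that the layers of edges adjacent in $G$ differ by at most one.

First let $e\in E_i$, and let $f\in R_i$ be above $e$. If $g\in R_i$ is above $f$, then some unit commodity contains $e$ and $g$, and hence $f$. So $f\in E_i$. This shows that no edge above $e$ belongs to $R_{i+1}$. Now let $e\in E_i$ and $f\in R_{i+1}$ lie on a unit commodity $P$. Every edge above $f$ lies on $P$ or is above $e$. Therefore all edges of $R_{i+1}$ above $f$ lie on $P$, and $f\in E_{i+1}$. This proves the claim.

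Each $K_{e,i}$ is a chain within one layer, so it is a clique of $G$. Define
\[
\bu'_0:=\bigotimes_{i=1}^n\bu_0,\qquad
\bu'_e:=\bigotimes_{i=1}^n\bu_{e,i},\qquad\text{where }
\bu_{e,i}:=\begin{cases}\bu_e&\text{if } i=\lambda(e),\\ \bar\bu_{K_{e,i}}&\text{otherwise.}\end{cases}
\]
Observation~\ref{obs:theta}(a) gives $\langle\bu'_0,\bu'_e\rangle=\|\bu'_e\|^2=x'_e$. Let $e,f\in B$ be adjacent in $G^+$. If $\lambda(e)=\lambda(f)$, they are adjacent in $G$, and their factors with index $\lambda(e)$ are orthogonal. Otherwise their layers differ by at least two. By the claim they are not adjacent in $G$, so they are comparable, say with $f$ above $e$. Then $f\in K_{e,\lambda(f)}$, and the factors with index $\lambda(f)$ are orthogonal. Hence $x'|_B\in\THB(G^+[B])$.

Finally, if $f$ is the highest edge of $B$ equal to or above $e$, then $\sum_ix(K_{e,i})\le h(e)-h(f)<1/2$. So $x'_e\ge x_e\big(1-\sum_ix(K_{e,i})\big)\ge x_e/2$. \qed
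\end{proof}

For the next three lemmas we fix a block $B$.

\begin{lemma}\label{lem:grading}
\begin{enumerate}
\item[(a)] We have $y\in\THB(G^+[Y])$ and $\sum_{e\in Y}w_ey_e\ge\sum_{e\in B}w_ex'_e$.
\item[(b)] If $e,f\in Y$ and $e$ is above $f$, then $w_e>w_f$.
\item[(c)] Let $e\in Y$ and $W>0$. The neighbors $f$ of $e$ in $G^+[Y]$ that are incomparable to $e$ and satisfy $w_f\le W$ have total weight at most $2kW$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The inequality holds because $w_{\psi(e)}\ge w_e$. Each fiber $\psi^{-1}(f)$ is a chain, and thus a clique of $G^+$. Assign to $f$ the sum of the vectors $\bu'_e$ over its fiber. By Observation~\ref{obs:theta}(a), it suffices to show that $e,e'$ are adjacent in $G^+$ whenever $\psi(e),\psi(e')$ are. This is clear if $e,e'$ are comparable. If not, then $\psi(e),\psi(e')$ are incomparable by Observation~\ref{obs:tree}. So they lie on a unit commodity, and this commodity also contains $e$ and $e'$.

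(b) This follows from the choice of $\psi(\cdot)$ as an edge farthest from the root.

(c) Each such neighbor lies on a unit commodity through $e$, on the side that does not contain $e$. There are at most $k$ such sides. By (b), the edges of $Y$ on one side have distinct powers of two as weights. \qed
\end{proof}

\begin{lemma}\label{lem:small}
The candidate for $Y_\infty$ is independent in $G^+$ and has expected weight at least $\frac{L^2}{16k}\sum_{e\in Y_\infty}w_ey_e$.
\end{lemma}

\begin{proof}
Independence is clear. We bound the second sum in~\eqref{eq:thin}. Charge each comparable pair to its lower member $e$. The edges of $Y$ above $e$ form a clique, so their $y$-mass is at most $1$. The charge to $e$ is therefore at most $p_ew_eL^2/(8k)\le p_ew_e/8$. Charge each incomparable pair to a member $e$ of largest weight. All probabilities are at most $1/(8k)$, so Lemma~\ref{lem:grading}(c) with $W=w_e$ bounds this charge by $p_ew_e/4$. Thus~\eqref{eq:thin} is at least $\frac12\sum_ep_ew_e$. \qed
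\end{proof}

The remaining classes are harder, because an edge can have $k$ neighbors of each possible weight. Step 4 exploits the fact that all essential pairs at a cluster come from commodities through its head. Large groups therefore have few essential pairs per edge.

\begin{lemma}\label{lem:class}
The candidate for $Y_q$ is independent in $G^+$ and has expected weight
\[
\Omega\!\left(\frac{L}{k\,\varphi(L/(24q))}\right)\cdot w(Y_q).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:grading}(a) and Observation~\ref{obs:theta}, the graph $G^+[Y_q]$ has a vector $(q+1)$-coloring, and every chain in $Y_q$ has fewer than $q$ edges. Recall that $q\le\sqrt\Lambda\le\Lambda/2$.

\smallskip
\emph{The weight of $Z_j$.}
Weights in one window differ by a factor less than $\Lambda$. So the edges of $Y'$ below a crowded edge $e$ have total weight at least $\Lambda w_e$. Each edge is below fewer than $q$ edges of $Y'$, so the crowded edges have total weight at most $q\,w(Y')/\Lambda\le w(Y')/2$. Hence $w(Y'')\ge w(Y_q)/4$. Since heads are not crowded, each cluster has at most $\Lambda^2$ edges.

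Suppose that a cluster contributes to $Z_i$ a group whose edges have weight $W$. This group weighs at least $2^iW$. All groups of type $i$ in the cluster together weigh at most $2^{i+1}(W+W/2+\cdots)=4\cdot2^iW$. Thus $\sum_iw(Z_i)\ge w(Y_q)/16$. As $\sum_{i\ge0}2^{-i/4}<7$, the chosen type satisfies
\begin{equation}\label{eq:Zj}
2^{j/4}w(Z_j)\ge w(Y_q)/112.
\end{equation}

\emph{Essential pairs.}
Distinct heads with the same window are incomparable. By Observation~\ref{obs:tree}, so are any two edges from their respective clusters. Each group is an antichain by Lemma~\ref{lem:grading}(b). Hence the edges of $Z_j$ in one window form an antichain, and a path contains at most two of them.

An essential pair is thus incomparable, so it lies on a unit commodity. By Observation~\ref{obs:tree}, this commodity contains the heads of both members. At most $k$ unit commodities pass through a given head, and each contains at most one pair from $Z_j$ in the window of that head. So each cluster meets at most $k$ essential pairs. Since its group in $Z_j$ consists of at least $2^j$ edges of equal weight,
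\begin{equation}\label{eq:ess}
\sum_{\{e,f\}\text{ essential}}(w_e+w_f)\le 2^{-j}k\,w(Z_j).
\end{equation}

\emph{Minor pairs.}
We bound the sum of $\min\{w_e,w_f\}$ over the minor pairs. Pairs within a cluster contribute at most $\Lambda^2w(Z_j)/2$. Comparable pairs, charged to their lower member, contribute at most $q\,w(Z_j)$. Any other minor pair is incomparable and has windows that differ by at least two, so its weights differ by a factor greater than $\Lambda$. Charge it to its heavier member $e$ and apply Lemma~\ref{lem:grading}(c) with $W=w_e/\Lambda$. These pairs contribute at most $2k\,w(Z_j)/\Lambda=2\Lambda^2w(Z_j)$. In total,
\begin{equation}\label{eq:minor}
\sum_{\{e,f\}\text{ minor}}\min\{w_e,w_f\}\le3\Lambda^2w(Z_j).
\end{equation}

\emph{Applying Proposition~\ref{prop:graph}.}
By~\eqref{eq:thin} and~\eqref{eq:minor}, we have $\Ex\,w(Z)\ge\frac34p\,w(Z_j)$. All adjacent pairs in $Z$ are essential, so~\eqref{eq:ess} gives
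\[
\Ex\,\mu(G^+[Z])\le p^2\,2^{-j}k\,w(Z_j)=\frac{2^{-j}\Lambda}{12}\,p\,w(Z_j)\le\frac d{12}\,p\,w(Z_j).
\]
Since $2^j\le\Lambda^2$, we have $d\ge\sqrt\Lambda\ge\max\{d_0,q\}$ and $\ln d\ge L/6$. Proposition~\ref{prop:graph} therefore applies to every outcome $Z$, and the candidate has expected weight at least
\[
\gamma(d,q)\Big(\frac34-\frac16\Big)p\,w(Z_j)\ \ge\ \frac{L}{2880\,k\,\varphi(L/(24q))}\;2^{j/4}w(Z_j).
\]
The lemma now follows from~\eqref{eq:Zj}. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
The output is feasible by Lemma~\ref{lem:blocks}(a). The running time is polynomial, because $d\le k=O(m)$ and the total weight after Step 0 is at most $4n^2$.

Fix a block $B$ and write $s_q:=L/(24q)$. The expectation of $w(F_B)$ is at least that of each candidate. So Lemmas~\ref{lem:small} and~\ref{lem:class} give
\[
\sum_{e\in Y}w_ey_e\le\sum_{e\in Y_\infty}w_ey_e+\sum_q\frac2q\,w(Y_q)
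\le O\Big(\frac k{L^2}\Big)\Big(1+\sum_qs_q\varphi(s_q)\Big)\,\Ex\,w(F_B).
\]
By~\eqref{eq:phi} we have $s\varphi(s)\le\min\{\sqrt s,2/s\}$. The numbers $s_q$ form a geometric progression with ratio $1/2$, so $\sum_qs_q\varphi(s_q)$ is bounded by an absolute constant. By Lemma~\ref{lem:grading}(a), Lemma~\ref{lem:blocks}(b) and the choice of the kept part in Step 1, the left-hand sides sum over all blocks to at least $w^\intercal x/20$. The theorem follows since $\UC\le k=O(\UC)$. \qed
\end{proof}

\begin{proof}[of Corollary~\ref{cor:tight}]
The upper bounds follow from the analysis above, which uses only that $k$ is an upper bound on $\UC$. Bhangale and Khot~\cite{BK} show that, for some $c>0$ and every sufficiently large constant $k$, a $(ck/\log^2k)$-approximation for maximum independent set in graphs of maximum degree $k$ would imply $\mathsf{NP}\subseteq\mathsf{BPP}$. These graphs correspond to \BPPT{} instances on stars with $C=\UC\le k$. \qed
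\end{proof}

\section{A $\frac{C+1}{2}$-approximation Algorithm}\label{sec:C}

We now return to the standard LP relaxation and the parameter $C\ge1$.

\begin{theorem}\label{thm:C}
There is a deterministic polynomial-time algorithm that returns a feasible solution of weight at least $\frac2{C+1}\OPT_{\mathrm{LP}}$ for every \BPPT{} instance.
\end{theorem}

\begin{corollary}\label{cor:C}
On instances of congestion $C$, the integrality gap of~\eqref{eq:LP} equals $(C+1)/2$.
\end{corollary}

\subsection{Description of the Algorithm}

Compute an optimal solution $x$ of~\eqref{eq:LP}, contract the edges with $x_e=0$, and root the tree. View each edge $e$ as an interval of length $x_e$. Walk along each commodity $P_i$ from one end, and mark the points at distance $1,2,3,\dots$ from that end. The marks cut $P_i$ into $\lceil x(P_i)\rceil\le\min\{b_i,n\}$ subpaths of length at most $1$, which we call \emph{pieces}. Pieces may be bent.

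Subdivide the tree at all marks, and call the edges of the resulting tree \emph{segments}. A segment $e$ has a length $y_e>0$ and inherits the weight of its original edge, so $\sum_ew_ey_e=\OPT_{\mathrm{LP}}$. The segments of one original edge form a path, which we call a \emph{guard}. Let $\mathcal P$ be the family of all pieces and guards. Every member of $\mathcal P$ has length at most $1$, and every segment lies in one guard and at most $C$ pieces. Let $N[e]$ be the union of the members of $\mathcal P$ that contain $e$.

Call a set of segments \emph{admissible} if it meets each member of $\mathcal P$ at most once. The segments of such a set come from distinct original edges, and at most $b_i$ of these edges lie on $P_i$. So an admissible set yields a feasible solution of the same weight.

We find an admissible set by fractional local ratio. Given real weights $w$ on the segments, let $X$ be the set of segments of positive weight. If $X=\emptyset$, return $\emptyset$. Otherwise choose $e\in X$ minimizing $y(N[e]\cap X)$, and obtain $w'$ by subtracting $w_e$ from the weight of each segment in $N[e]\cap X$. Recurse on $w'$ to get a set $F'$. Return $F'\cup\{e\}$ if this set is admissible, and $F'$ otherwise.

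\subsection{Analysis}

The guards raise the congestion to $C+1$. The following lemma shows that they do not affect the bound on the cheapest neighborhood.

\begin{lemma}\label{lem:cheap}
Every nonempty set $X$ of segments contains a segment $e$ with $y(N[e]\cap X)\le(C+1)/2$.
\end{lemma}

\begin{proof}
Let the \emph{mass} of a path $Q$ be $y(Q\cap X)$, and let the \emph{depth} of a vertex be the mass of its path to the root. Choose $e\in X$ whose lower end $v$ has maximum depth. Then $v$ has maximum depth among all vertices, and no segment of $X$ is below $e$.

Let $P\in\mathcal P$ contain $e$. Let $U_P$ be the path from the apex of $P$ to $v$, and let $Q_P$ be the side of $P$ that does not contain $e$. Then $P\cap X\subseteq U_P\cup Q_P$. By the choice of $v$, the mass of $Q_P$ is at most that of $U_P$. The two masses sum to at most $1$, so $Q_P$ has mass at most $1/2$.

Among the members of $\mathcal P$ that contain $e$, let $P^*$ have the highest apex, preferring a piece in case of a tie. Then $P^*$ contains every $U_P$. If no piece through $e$ is bent, all $Q_P$ are empty, and $y(N[e]\cap X)\le y(P^*)\le1$.

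Otherwise, consider a bent piece through $e$. Its apex has at least two children, so it is not a subdivision vertex. It is therefore at least as high as the apex of the guard of $e$. Consequently $P^*$ is a piece. The guard has $Q_P=\emptyset$, and at most $C-1$ further pieces contain $e$. So $y(N[e]\cap X)\le1+(C-1)/2$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:C}]
Put $\alpha:=2/(C+1)$. We show by induction on $|X|$ that the recursion returns an admissible set $F\subseteq X$ with $w(F)\ge\alpha\sum_{f\in X}w_fy_f$. This is trivial for $X=\emptyset$.

The segments of positive $w'$-weight form a subset of $X\setminus\{e\}$, and the other segments of $X$ have $w'_f\le0$. So induction gives $w'(F')\ge\alpha\sum_{f\in X}w'_fy_f$. The returned set $F$ meets $N[e]\cap X$, and $w'_e=0$. By Lemma~\ref{lem:cheap},
\[
w(F)\ge w'(F')+w_e\ge\alpha\sum_{f\in X}w'_fy_f+\alpha\,w_e\,y(N[e]\cap X)=\alpha\sum_{f\in X}w_fy_f.
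\]
For the initial weights, the right-hand side is $\alpha\OPT_{\mathrm{LP}}$. There are at most $n(m+1)$ segments, so the running time is polynomial. \qed
\end{proof}

\subsection{Integrality Gap}

\begin{proof}[of Corollary~\ref{cor:C}]
Theorem~\ref{thm:C} gives the upper bound. The matching example appears in~\cite{FLPP}. Take a star with $C+1$ edges of weight $1$ and a unit commodity for each pair of edges. Its optimum is $1$, while $x\equiv1/2$ is feasible for~\eqref{eq:LP}. \qed
\end{proof}

\appendix

\section{Missing Proofs for the $O(\UC/\log^2\UC)$-approximation}\label{app:graph}

We derive Proposition~\ref{prop:graph} from its unweighted version. In this appendix, $n$ denotes the number of vertices of $H$.

\begin{lemma}\label{lem:unweighted}
Let $d_0$ be a sufficiently large absolute constant, $d\ge d_0$ and $1\le q\le d$. Let $H$ be a graph with $n$ vertices, at most $dn/2$ edges and a vector $(q+1)$-coloring. Given $H$, $d$ and $q$, a randomized algorithm finds an independent set of expected size at least $\gamma(d,q)\,n$ in time polynomial in $n$ and $d$.
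\end{lemma}

\subsection{Description of the Annealing Algorithm}

We start from a random vertex set and slowly increase a penalty on the edges inside it, while decreasing a penalty on its size. The vector coloring guarantees that the free energy barely drops along the way.

For $S\subseteq V(H)$, let $c(S)$ be the number of edges inside $S$. For $\theta>0$ put
\[
U_\theta(S):=-q\,\varphi(\theta)\,|S|-\theta\,c(S),
\]
and let $\pi_\theta$ be the distribution on subsets of $V(H)$ proportional to $\exp U_\theta$. Writing $t:=\mathrm{e}^{-\theta}$, we note that $U_\theta(S)$ is concave in $\theta$ with derivative
\[
U'_\theta(S)=\frac{qt}{1-t}\,|S|-c(S).
\]
To \emph{resample} a vertex $v$ at $\theta$, we redraw its membership in $S$ from its conditional law under $\pi_\theta$. That is, we include $v$ with probability $r_v/(1+r_v)$, where
\[
r_v:=\mathrm{e}^{-q\varphi(\theta)}\,t^{|N_H(v)\cap S|}\in(0,1].
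\]

Set
\[
\ell:=\ln d,\qquad\theta_0:=\varphi\Big(\frac\ell{4q}\Big),\qquad\rho:=\frac\ell{2d\theta_0},\qquad R:=\lceil d^6n^4\rceil.
\]
By~\eqref{eq:phi} and $1\le q\le d$, we have $d^{-1/4}\le\theta_0\le\ln(1+4d/\ell)<\ell$. Hence
\begin{equation}\label{eq:rho}
1/(2d)\le\rho\le\ell\,d^{-3/4}<1.
\end{equation}
Let $\delta:=(\ell-\theta_0)/R$ and $\theta_i:=\theta_0+i\delta$.

The algorithm first includes each vertex in $S$ independently with probability $\rho$. For $i=1,\dots,R$, it resamples a uniformly random vertex at $\theta_i$. Finally it deletes one end of each edge inside $S$, which leaves an independent set of size at least $|S|-c(S)$. We analyze the algorithm with exact probabilities. Computing them to polynomially many bits changes the output law negligibly, and the last estimate below has enough slack to absorb this.

\subsection{Analysis}

Fix $\theta$. For a distribution $\nu$ on subsets of $V(H)$, let $\nu^v$ be the distribution obtained by resampling $v$ at $\theta$, and let $\varepsilon_\theta(\nu):=\max_v\|\nu-\nu^v\|_1$.

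\begin{lemma}\label{lem:moment}
For every distribution $\nu$ and every $\theta>0$, with $t=\mathrm{e}^{-\theta}$,
\[
\Ex_\nu\,U'_\theta\ \ge\ -\frac{q\,n^2}{2(1-t)}\,\varepsilon_\theta(\nu).
\]
\end{lemma}

\begin{proof}
Write $\varepsilon:=\varepsilon_\theta(\nu)$. Let $s_v$ be the indicator of $v\in S$, and put $\xi_v:=s_v-(1-s_v)r_v\in[-1,1]$. Under $\nu^v$, the conditional mean of $\xi_v$ given $S\setminus\{v\}$ is zero. Therefore
\begin{equation}\label{eq:local}
|\Ex_\nu[g\,\xi_v]|\le\varepsilon\quad\text{whenever $|g|\le1$ and $g$ does not depend on $s_v$.}
\end{equation}
We use this to estimate $\Ex_\nu[\xi_u\xi_v]$.

\emph{Case 1: $u=v$.} We have $\xi_v^2=(1+r_v)s_v-r_v\xi_v$, so $\Ex_\nu\,\xi_v^2\le2\,\Ex_\nu s_v+\varepsilon$.

\emph{Case 2: $u\ne v$ are not adjacent.} Then $\xi_u$ does not depend on $s_v$, so $|\Ex_\nu[\xi_u\xi_v]|\le\varepsilon$.

\emph{Case 3: $u$ and $v$ are adjacent.} Write $r_u=a\,t^{s_v}$, where $a\in(0,1]$ depends on neither $s_u$ nor $s_v$. With $g:=s_u-(1-s_u)a$ we have
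\[
\xi_u=g+(1-t)\,a(1-s_u)s_v,\qquad s_v\xi_u=s_us_v-t\,a(1-s_u)s_v.
\]
Multiply the first identity by $\xi_v$, use $s_v\xi_v=s_v$, and substitute the second identity. This gives
\[
\xi_u\xi_v=\frac{1-t}t\,s_us_v+g\,\xi_v-\frac{1-t}t\,s_v\xi_u.
\]
By~\eqref{eq:local}, $\Ex_\nu[\xi_u\xi_v]$ differs from $\frac{1-t}t\,\Ex_\nu[s_us_v]$ by at most $\varepsilon/t$.

Now let $(\bz_v)$ be a vector $(q+1)$-coloring of $H$. Summing over all ordered pairs of vertices, we get
\[
0\le\Ex_\nu\Big\|\sum_v\xi_v\bz_v\Big\|^2\le2\,\Ex_\nu|S|-\frac{2(1-t)}{qt}\,\Ex_\nu\,c(S)+\frac{n^2\varepsilon}t.
\]
Multiplying by $qt/(2(1-t))$ proves the lemma. \qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:unweighted}]
Let $\nu_i$ be the law of $S$ after $i$ steps. We track the free energy
\[
\Phi_\theta(\nu):=\Ent(\nu)+\Ex_\nu U_\theta=\ln\sum_S\exp U_\theta(S)-\KL(\nu\,\|\,\pi_\theta),
\]
where $\Ent$ is the Shannon entropy and $\KL$ is the relative entropy, both with natural logarithms.

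\smallskip
\emph{The start.}
We have $q\varphi(\theta_0)=\ell/4$ and $\Ex_{\nu_0}c(S)\le\rho^2dn/2$. Using~\eqref{eq:rho} and the fact that $d$ is large,
\begin{equation}\label{eq:start}
\Phi_{\theta_0}(\nu_0)\ge n\rho\Big(\ln\frac1\rho-\frac\ell4-\frac{\theta_0d\rho}2\Big)\ge n\rho\Big(\frac\ell4-\ln\ell\Big)\ge\frac{n\rho\ell}5.
\end{equation}

\emph{One step.}
Let $\theta:=\theta_i$, $\nu:=\nu_{i-1}$ and $\varepsilon:=\varepsilon_\theta(\nu)$. The chain rule for relative entropy and Pinsker's inequality give
\[
\Phi_\theta(\nu^v)-\Phi_\theta(\nu)=\KL(\nu\,\|\,\nu^v)\ge\tfrac12\|\nu-\nu^v\|_1^2.
\]
Since $\nu_i$ is the average of the distributions $\nu^v$ and $\Phi_\theta$ is concave, $\Phi_\theta(\nu_i)\ge\Phi_\theta(\nu)+\varepsilon^2/(2n)$.

Next, $1-\mathrm{e}^{-\theta}\ge1-\mathrm{e}^{-\theta_0}=\mathrm{e}^{-\ell/(4q)}\ge d^{-1/4}$. The concavity of $U_\theta$ in $\theta$ and Lemma~\ref{lem:moment} thus give
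\[
\Phi_\theta(\nu)-\Phi_{\theta_{i-1}}(\nu)\ge\delta\,\Ex_\nu U'_\theta\ge-\delta d^2n^2\varepsilon.
\]
Adding the two estimates and minimizing over $\varepsilon$, we obtain
\[
\Phi_{\theta_i}(\nu_i)-\Phi_{\theta_{i-1}}(\nu_{i-1})\ge\frac{\varepsilon^2}{2n}-\delta d^2n^2\varepsilon\ge-\frac{\delta^2d^4n^5}2.
\]
As $\delta\le\ell/R$, the total loss over all $R$ steps is at most $\ell^2d^4n^5/(2R)\le n/d$.

\smallskip
\emph{The end.}
Every distribution $\nu$ satisfies
\[
\Ent(\nu)-\ell\,\Ex_\nu|S|\le\ln\sum_S\mathrm{e}^{-\ell|S|}=n\ln(1+1/d)\le n/d.
\]
Since $\theta_R=\ell$ and $U_\ell(S)\le-\ell\,c(S)$, it follows that $\Phi_{\theta_R}(\nu_R)\le\ell\,\Ex_{\nu_R}[|S|-c(S)]+n/d$. Combining this with~\eqref{eq:start} and the bound on the total loss gives
\[
\Ex_{\nu_R}[|S|-c(S)]\ge\frac{n\rho}5-\frac{2n}{d\ell}\ge\frac{n\rho}8\ge\gamma(d,q)\,n.
\]
Here we used $\rho\ge1/(2d)$, that $\ell$ is large, and that $\gamma(d,q)=\rho/10$. \qed
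\end{proof}

\subsection{Proof of Proposition~\ref{prop:graph}}

\begin{proof}
If $2\mu(H)\ge d\,w(V(H))$, return the empty set. Otherwise, build an unweighted graph $\hat H$ as follows. Its vertices are the pairs $(v,\sigma)$, where $v\in V(H)$ and $\sigma$ is a binary string of length $\log_2w_v$. Join $(u,\sigma)$ and $(v,\sigma')$ if $uv\in E(H)$ and one of the two strings is a prefix of the other, allowing equality.

The graph $\hat H$ has $w(V(H))$ vertices and $\mu(H)$ edges, and it inherits the vector coloring of $H$. Lemma~\ref{lem:unweighted} yields an independent set $\hat I$ of $\hat H$ with $\Ex|\hat I|\ge\gamma(d,q)\,w(V(H))$.

Draw a uniformly random binary string $\tau$ of length $\max_v\log_2w_v$. Let $I$ consist of all $v$ such that $(v,\sigma)\in\hat I$ for the prefix $\sigma$ of $\tau$ of length $\log_2w_v$. Of any two prefixes of $\tau$, one is a prefix of the other, so $I$ is independent in $H$. Each $(v,\sigma)\in\hat I$ contributes weight $w_v$ to $I$ with probability $1/w_v$. Hence $\Ex\,w(I)=\Ex|\hat I|\ge\gamma(d,q)\,w(V(H))$. \qed
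\end{proof}

\end{document}
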